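\documentclass[11pt]{amsart}
\usepackage{amssymb}

\begin{document}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\def\theremark{\unskip}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\D{{\mathbb D}}
\def\B{{\mathbb B}}
\def\Hs{{\mathcal H}}
\def\dist{\operatorname{dist}}
\def\e{\varepsilon}
\def\ov{\overline}

\title[Singularities of critical dimension]{Plurisubharmonic functions and K\"ahler metrics with singularities of critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact complex manifold of dimension $n\ge 2$ carries a K\"ahler metric, and even a positive line bundle, outside a closed set of finite $(2n-3)$-dimensional Hausdorff measure. Likewise, locally bounded plurisubharmonic functions can be continued into any compact hole, after enlarging it slightly, with a compact singular set of finite $(2n-2)$-dimensional measure. Both results become false if finite measure is replaced by zero measure. We also show that a closed set of finite $(2n-2)$-dimensional measure is removable for all plurisubharmonic functions if almost none of its tangent planes are complex.
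\end{abstract}

\maketitle

\section{Introduction}

How large must a closed set be in order to carry the singularities of a plurisubharmonic (psh) function, a K\"ahler metric or a closed positive current? We refer to Harvey-Polking \cite{HarveyPolking} for the classical work on this question. In terms of the Hausdorff measures $\Hs^m$, the basic lower bounds are due to Shiffman and Harvey:

\begin{theorem}[cf. \cite{Shiffman}, \cite{Harvey}]\label{th:classical}
Let $X$ be a complex manifold of dimension $n\ge 2$, and let $E,F\subset X$ be closed.
\begin{enumerate}
\item If $\Hs^{2n-2}(E)=0$, then every psh function on $X\backslash E$ has a psh extension to $X$.
\item If $\Hs^{2q-1}(F)=0$, then every closed positive current of bidimension $(q,q)$ on $X\backslash F$ has a closed positive extension to $X$.
\end{enumerate}
\end{theorem}

For sets of finite positive measure there are obvious exceptions: the function $-\log|z_1|$, and the current of integration over a piece of a subvariety. These come from analytic sets, and the known results suggest that a good deal of rigidity survives in the critical dimension. Siu \cite{Siu} proved that a psh function extends across an irreducible hypersurface once it extends across one of its points. Chen-Wu-Wang \cite{CWW} generalized this Thullen type theorem to closed complete pluripolar sets, by means of an Ohsawa-Takegoshi type theorem on complete K\"ahler domains. They also showed that closed polar sets, which include all closed sets of finite $\Hs^{2n-2}$ measure, are removable for psh functions of class $W^{1,2}$. X. Wang \cite{Wang} proved that compact complete pluripolar sets are removable for all psh functions. As for K\"ahler metrics, Miyaoka \cite{Miyaoka} showed that a compact complex manifold which is K\"ahler outside a point is K\"ahler.

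The purpose of this paper is to show that for general closed sets this rigidity is lost as soon as the measures in Theorem \ref{th:classical} are allowed to be finite.

\begin{theorem}\label{th:psh}
Let $X$ be a complex manifold of dimension $n\ge 2$, $K\subset X$ a compact set and $U$ a neighborhood of $K$. For every locally bounded $\varphi\in PSH(X\backslash K)$ there are a compact set $E\subset U$ with $\Hs^{2n-2}(E)<\infty$ and a function $u\in PSH(X\backslash E)\cap L^1_{\rm loc}(X)$ such that $u=\varphi$ on $X\backslash U$, and $u$ is smooth and strictly psh near $K\backslash E$. If $\varphi$ is smooth, then $u$ may be chosen smooth on $X\backslash E$.
\end{theorem}

Taking $X=\C^n$ and $\varphi=0$, we get a \emph{compact} set of finite $\Hs^{2n-2}$ measure which is not removable for psh functions. Taking $K=X$, we see that every compact complex manifold has a smooth strictly psh function outside such a set. The theorem also applies to the psh functions of Bedford-Taylor \cite{BedfordTaylor}, which have no psh continuation into a hole.

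For K\"ahler metrics the exceptional set can be made one dimension smaller.

\begin{theorem}\label{th:kahler}
Let $X$ be a compact complex manifold of dimension $n\ge 2$, and $\gamma$ the $(1,1)$-form of a Hermitian metric on $X$.
\begin{enumerate}
\item There is a closed set $F$ with $\Hs^{2n-3}(F)<\infty$ such that $X\backslash F$ carries a holomorphic line bundle with a smooth metric of strictly positive curvature. In particular, $X\backslash F$ is K\"ahler.
\item $\gamma$ is a weak limit of K\"ahler forms with integrable coefficients, each defined outside a closed set of finite $\Hs^{2n-3}$ measure.
\item For each $1\le q\le n-1$ there are a closed set $F$ with $\Hs^{2q-1}(F)<\infty$ and a smooth closed $(n-q,n-q)$-form $\omega\ge \gamma^{n-q}$ on $X\backslash F$.
\end{enumerate}
\end{theorem}

Here and below, inequalities between forms refer to strong positivity. The case $q=1$ of (3) says that every compact complex manifold is balanced outside a closed set of finite length. For all $n$ and $q$, the Hopf manifold shows that $F$ cannot in general have measure zero (see \S\,4).

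Both theorems are deduced from the existence of closed positive ``bump forms''. Let $\B_r$ be the ball of radius $r$ about $0\in\C^n$, and put $\B=\B_1$, $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\beta=dd^c|z|^2$. We say that a function has \emph{logarithmic poles} on an open set if it is locally equal almost everywhere to $\psi-\log|h|^2$, with $\psi$ smooth and $h\not\equiv0$ holomorphic.

\begin{theorem}\label{th:bump}
Let $p,q\ge 1$ and $p+q=n$. There are $r>0$, a compact set $F\subset \ov{\B}_{3/4}$ with $\Hs^{2q-1}(F)<\infty$, and a smooth closed $(p,p)$-form $\omega\ge 0$ on $\C^n\backslash F$, such that
$$
\omega\ge\beta^p\ \ {\rm on}\ \B_r\backslash F,\ \ \ \ \omega=0\ \ {\rm outside}\ \ov{\B}_{3/4}.
$$
For $p=1$ we may require in addition that $\omega$ has integrable coefficients, and that $\omega=dd^cu$ on $\C^n\backslash E$, where
\begin{enumerate}
\item $E$ is compact, $F\subset E\subset \ov{\B}_{3/4}$ and $\Hs^{2n-2}(E)<\infty$;
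\item $u\in L^1(\C^n)\cap C^\infty(\C^n\backslash E)$ is nonnegative, vanishes outside $\ov{\B}_{3/4}$, and has logarithmic poles on $\C^n\backslash F$.
\end{enumerate}
\end{theorem}

The construction is explicit. We smooth the current of integration over a cone $\{f=0\}$ of large degree $N$ inside a tube $\{|f|\le\lambda\}$. If $\lambda$ is about $\rho^N$, the tube contains a ball of radius about $\rho$, while its width at unit distance from the vertex is only $\rho^N$. To cut the form off, we let $\lambda$ tend to zero at the boundary of the unit polydisc. The difficulty is that positivity requires $\log\lambda$ to be psh, which the maximum principle forbids. However, a lacunary product of the kind studied by Bagemihl-Erd\H{o}s-Seidel \cite{BES} confines the loss of positivity to balls whose total $(2q-1)$-dimensional content is much smaller than that of the central ball. We repair each of these balls with a rescaled copy of the same form, and repeat. This last step is in the spirit of the constructions of thin Cantor sets with large polynomial hulls by Vitushkin and J\"oricke (see \cite{Joricke}).

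Theorem \ref{th:bump} also shows that the Thullen type and Ohsawa-Takegoshi type theorems of \cite{CWW} do not carry over from complete pluripolar sets to polar sets (see Proposition \ref{prop:fail}).

Up to a null set, our set $E$ is a countable union of pieces of complex hypersurfaces. The last result shows that complex tangents are unavoidable.

\begin{theorem}\label{th:removable}
Let $E$ be a closed subset of a domain $\Omega\subset\C^n$, $n\ge2$, with locally finite $\Hs^{2n-2}$ measure. Suppose that for every $C^1$ submanifold $M$ of real codimension two,
$$
\Hs^{2n-2}\left(\{x\in E\cap M: T_xM\ {\rm is\ a\ complex\ hyperplane}\}\right)=0.
$$
Then every psh function on $\Omega\backslash E$ has a psh extension to $\Omega$.
\end{theorem}

This contains Theorem \ref{th:classical}(1) and the case of smooth generic submanifolds of codimension two (cf. Pflug \cite{Pflug}, Karpova \cite{Karpova}). It also covers all purely unrectifiable closed sets of locally finite $\Hs^{2n-2}$ measure.

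\section{Thin tubes around a cone}

In this section and the next we fix $p,q\ge1$ with $p+q=n$, and put $m=2q-1$. The letter $C$ denotes positive constants which may depend on $n,p$ and on choices made once for all, but never on the parameters $\sigma,\rho,\e,k$.

Recall that a $(p,p)$-form is \emph{strongly positive} if at each point it is a sum of forms $i\alpha_1\wedge\bar\alpha_1\wedge\cdots\wedge i\alpha_p\wedge\bar\alpha_p$ with $\alpha_j$ of type $(1,0)$. This property is preserved by holomorphic pull-backs, and it holds for the $p$-th power of a semipositive $(1,1)$-form. The strongly positive cone spans the real $(p,p)$-forms (\cite{DemaillyBook}, Chapter III, \S\,1). Averaging an interior point over the unitary group, we see that $\beta^p$ is an interior point. Hence $-C|\alpha|\beta^p\le\alpha\le C|\alpha|\beta^p$ for every real $(p,p)$-form $\alpha$.

Fix a smooth convex function $\mu$ on $\R$ with $\mu(x)=x$ for $x\ge0$ and $\mu'(x)=e^x$ for $x\le-2$. Then $0<\mu'\le1$ and $\mu>-3$. For a complex vector $w$ and $s>0$, put
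$$
\ell(w,s)=\mu\left(\log(|w|^2/s^2)\right)+\log s^2 .
$$
This function is smooth, also at $w=0$. It equals $\log|w|^2$ when $|w|\ge s$, and
\begin{equation}\label{eq:ell}
\max\{\log|w|^2,\log s^2-3\}\le \ell(w,s)\le\max\{\log|w|^2,\log s^2\}.
\end{equation}

On the unit polydisc $\D^n$ we define
$$
t(z)=\Big(\sum_{j=1}^n\frac1{1-|z_j|^2}\Big)^{-1},\ \ \ \ \Lambda_k=\{2^{-k-1}\le t\le2^{-k}\},\ \ k\ge1.
$$
The sets $\Lambda_k$ are compact and cover $\D^n$. Moreover,
\begin{equation}\label{eq:t}
t\le\min_j(1-|z_j|^2)\le nt,\ \ \ \ |\nabla t|\le C,\ \ \ \ |\nabla^2t|\le C/t.
\end{equation}
The first lemma provides the radius $\lambda$ of the tube.

\begin{lemma}\label{lm:radius}
There are $c_0>0$ and finite sets $P_k\subset\{\zeta\in\C:c_0\le|\zeta|\le1\}$ with $\#P_k\le C2^k$ such that the following holds. For each $0<\sigma<1$ there is a real function $G\in C^\infty(\D^n)$ satisfying, with $\e_k=\sigma4^{-k}$,
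\begin{enumerate}
\item $G(0)=0$, and $G$ is independent of $\sigma$ on a fixed neighborhood of $0$;
\item $\lambda:=\sigma^{n+1}e^{-G/2}\le C\e_k$ on $\Lambda_k$;
\item if $z\in\Lambda_k$ and $dd^cG(z)\neq0$, then $\dist(z_j,P_k)\le C\e_k$ for some $j$;
\item $|dd^cG|\le C4^k\e_k^{-2}$ on $\Lambda_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $L$ with $e^{L/3}\ge2^{2n+2}+1$. Put $\delta=\sigma t^2$, so that $\delta<1/4$ and $\delta\asymp\e_k$ on $\Lambda_k$. Define
$$
g_\nu(\zeta)=1-e^L\zeta^{2^\nu},\ \ \ \ G(z)=\sum_{j=1}^n\sum_{\nu=0}^\infty\ell\left(g_\nu(z_j),\delta(z)\right).
$$
On a compact subset of $\D^n$, all but finitely many terms equal the pluriharmonic functions $\log|g_\nu(z_j)|^2$, and the series converges uniformly. Thus $G$ is smooth.

For $0<|\zeta|<1$, let $\nu_0=\nu_0(\zeta)\in{\mathbb Z}$ be determined by
$$
2L/3\le2^{\nu_0}\log(1/|\zeta|)<4L/3,
$$
and set $\nu_0(0)=-\infty$. With $\nu_0^+=\max\{\nu_0,0\}$ we have
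\begin{equation}\label{eq:nu}
2^{-\nu_0^+}\asymp1-|\zeta|^2 .
\end{equation}
The definition of $\nu_0$ gives
\begin{eqnarray*}
|g_\nu(\zeta)| & \ge & e^{L/3}-1\ge2^{2n+2}\ \ \ \ {\rm for}\ 0\le\nu<\nu_0,\\
|g_\nu(\zeta)-1| & \le & \exp(-2^{\nu-\nu_0}L/6)\le1/2\ \ \ \ {\rm for}\ \nu>\nu_0 .
\end{eqnarray*}
In particular, near a given point $z$, every term of $G$ with $\nu\neq\nu_0(z_j)$ equals $\log|g_\nu|^2$ and is pluriharmonic. Since $\nu_0<0$ when $|\zeta|\le e^{-4L/3}$, we get (1).

Using these two estimates, together with (\ref{eq:ell}) for the term $\nu=\nu_0$, we find
$$
\sum_\nu\ell(g_\nu(z_j),\delta)\ge(4n+4)\,\nu_0^+(z_j)\log2+\log\delta^2-C .
$$
By (\ref{eq:nu}) and (\ref{eq:t}), it follows that
$$
\lambda^2=\sigma^{2n+2}e^{-G}\le C\sigma^{2n+2}\delta^{-2n}t^{4n+4}=C\delta^2,
$$
which is (2).

A term can contribute to $dd^cG(z)$ only if $\nu=\nu_0(z_j)\ge0$ and $|g_\nu(z_j)|\le\delta(z)$. In this case $2^\nu\le C_1/t(z)$ for a constant $C_1$, by (\ref{eq:nu}). Furthermore,
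$$
z_j=c\,(1-g_\nu(z_j))^{2^{-\nu}}
$$
for some zero $c$ of $g_\nu$, where we take the principal branch. Hence $|z_j-c|\le C\delta(z)$. This proves (3), with $c_0=e^{-L}$ and $P_k$ the set of zeros of those $g_\nu$ for which $2^\nu\le C_12^{k+1}$.

Finally, such a term equals $\ell(g_\nu/\delta,1)+\log\delta^2$. At the point $z$ we have, by (\ref{eq:t}) and $2^\nu\le C_1/t$,
$$
|g_\nu/\delta|\le1,\ \ \ |\nabla(g_\nu/\delta)|\le\frac C{t\delta},\ \ \ |\nabla^2(g_\nu/\delta)|\le\frac C{t^2\delta},\ \ \ |\nabla^2\log\delta|\le\frac C{t^2}.
$$
At most $n$ terms contribute, so $|dd^cG|\le C(t\delta)^{-2}$. This is (4).
\end{proof}

Next we choose the cone. Put $N=2n(n+1)$ and
$$
f=(f_1,\dots,f_p),\ \ \ f_a(z)=\sum_{j=1}^nj^{a-1}z_j^N,\ \ \ Z=\{f=0\}.
$$
Any $p$ columns of the matrix $(j^{a-1})$ are linearly independent. So a point of $Z\backslash\{0\}$ has at least $p+1$ nonzero coordinates, and $df$ has rank $p$ there. Thus $Z\backslash\{0\}$ is a nonempty complex manifold of dimension $q$. Since the radial vector field is tangent to $Z$, the set $Z_j=Z\cap\{z_j=1\}$ is a closed complex submanifold of dimension $q-1$. Put
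$$
\Gamma_0=Z\cap\partial\D^n,\ \ \ \ D_0=Z\cap\ov{\D}^n,
$$
where $\partial\D^n$ is the topological boundary. The set $\Gamma_0$ is covered by the images of $[0,2\pi]\times(Z_j\cap\ov{\D}^n)$ under $(y,z)\mapsto e^{iy}z$, and $D_0$ is the cone over $\Gamma_0$. Hence
$$
\Hs^m(\Gamma_0)<\infty,\ \ \ \ \Hs^{2q}(D_0)<\infty .
$$

\begin{lemma}\label{lm:cover}
For all sufficiently small $\e>0$, all $j$ and all $c\in\C$ with $c_0\le|c|\le1$, the set
$$
\{z\in\ov{\D}^n:|z_j-c|\le\e,\ |f(z)|\le\e\}
$$
can be covered by $C\e^{2-2q}$ balls of radius $C\e$.
\end{lemma}

\begin{proof}
By the implicit function theorem and compactness, $\dist(z,Z)\le C|f(z)|$ for $z\in\ov{\D}^n$ with $|z|\ge c_0/2$. So for $z$ in the given set there is $z'\in Z$ with $|z-z'|\le C\e$, and then $|z_j'-c|\le C\e$. The point $z'/z'_j$ lies in a fixed compact part of $Z_j$, and $|z-cz'/z_j'|\le C\e$. That compact part is covered by $C\e^{2-2q}$ balls of radius $\e$.
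\end{proof}

With $\lambda$ as in Lemma \ref{lm:radius}, define on $\D^n$
$$
\Psi=\ell(f,\lambda),\ \ \ \ \Theta_0=(dd^c\Psi)^p .
$$
Where $|f|>\lambda$ we have $\Theta_0=(dd^c\log|f|^2)^p=0$, because $dd^c\log|f|^2$ is pulled back from ${\mathbb P}^{p-1}$. Since $\lambda\to0$ at $\partial\D^n$, the form $\Theta_0$ vanishes near every point of $\partial\D^n\backslash Z$. Extending it by zero, we obtain a smooth closed form on $\C^n\backslash\Gamma_0$.

\begin{lemma}\label{lm:error}
Let $\sigma$ be sufficiently small. Then $\Theta_0\ge0$ outside the union of the sets
$$
W_k=\{z\in\Lambda_k:|f(z)|\le\lambda(z),\ dd^cG(z)\neq0\},
$$
and $W_k$ is covered by $C2^k\e_k^{2-2q}$ balls of radius $C\e_k$ with centers in $W_k$. Moreover, $\Theta_0\ge-a_k\beta^p$ on $W_k$ for some finite $a_k>0$. If $p=1$, we may take $a_k=C4^k\e_k^{-2}$, and $\Theta_0$ has integrable coefficients.
\end{lemma}

\begin{proof}
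On $\D^n\backslash Z$, put $x=\log|f|^2-\log\lambda^2$. Then
$$
dd^c\Psi=\frac i{2\pi}\mu''(x)\,\partial x\wedge\bar\partial x+\mu'(x)\,dd^c\log|f|^2-(1-\mu'(x))\,dd^cG .
$$
Hence $dd^c\Psi\ge-C|dd^cG|\beta$, and by continuity this holds on all of $\D^n$. In particular $\Theta_0\ge0$ wherever $dd^cG=0$, which gives the first assertion.

The covering is obtained from Lemma \ref{lm:radius}(2),(3) and Lemma \ref{lm:cover}, applied with $c\in P_k$ and $\e=C\e_k$. After doubling the radii we may move the centers into $W_k$. The number $a_k$ exists because $\Lambda_k$ is compact, and for $p=1$ its value comes from Lemma \ref{lm:radius}(4).

It remains to prove integrability for $p=1$. Put $g=\sum_ka_k{\bf 1}_{W_k}$. Then $\Theta_0+g\beta\ge0$ and
$$
\int g\le C\sum_k4^k\e_k^{-2}\cdot2^k\e_k^{4-2n}\cdot\e_k^{2n}=C\sum_k8^k\e_k^2<\infty .
$$
Define
\begin{equation}\label{eq:v0}
v_0=\Psi-\log|f|^2\ \ {\rm on}\ \D^n,\ \ \ \ v_0=0\ \ {\rm outside}\ \D^n .
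\end{equation}
Since $\Hs^{2n-2}(\Gamma_0)=0$, almost every complex line parallel to the $z_j$-axis misses $\Gamma_0$. On such a line $v_0$ has compact support, and the distribution $dd^cv_0$ is $\Theta_0$ minus the Dirac masses at the zeros of $f$ in $\D^n$. So the integral of $\Theta_0$ over the line is at most $N$. By Fubini's theorem, the diagonal coefficients of the semipositive form $\Theta_0+g\beta$ are integrable. Hence so are all its coefficients.
\end{proof}

\section{Proof of Theorem \ref{th:bump}}

We first combine finitely many tubes into a form whose negative part is dominated by small copies of its positive part. For an affine automorphism $S$ of $\C^n$ we write $S_*=(S^{-1})^*$.

\begin{proposition}\label{prop:block}
There are $0<r<1/2$, a compact set $\Gamma\subset\B_{1/2}$ with $\Hs^m(\Gamma)<\infty$, a smooth closed real $(p,p)$-form $\Theta$ on $\C^n\backslash\Gamma$ vanishing outside $\B_{1/2}$, and countably many maps $S_i(z)=x_i+s_iz$ and positive integers $b_i$, with the following properties.
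\begin{enumerate}
\item $|x_i|\le1/2$, $0<s_i\le1/4$, $\sum_is_i^m\le1/2$, and every neighborhood of $\Gamma$ contains $x_i$ for all but finitely many $i$.
\item With $\theta=r^{-2p}\,{\bf 1}_{\B_r}\,\beta^p$, we have
\begin{equation}\label{eq:key}
\Theta\ge\theta-\sum_ib_i\,(S_i)_*\theta\ \ \ \ {\rm on}\ \C^n\backslash\Gamma .
\end{equation}
\end{enumerate}
If $p=1$, we have in addition:
\begin{enumerate}
\item[(3)] $\sum_ib_is_i^{2n-2}\le1/2$, and $\Theta$ has integrable coefficients.
\item[(4)] $\Theta=dd^cv$ outside a compact set $D$ with $\Gamma\subset D\subset\B_{1/2}$ and $\Hs^{2n-2}(D)<\infty$. Here $v\in L^1(\C^n)\cap C^\infty(\C^n\backslash D)$ is nonnegative, vanishes outside $\B_{1/2}$, and has logarithmic poles on $\C^n\backslash\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0<\rho<1$ be small, and take $\sigma=\rho^{2n}$ in \S\,2. Then $\sigma^{n+1}=\rho^N$, and the homogeneity of $f$ gives
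$$
\Psi(\rho\zeta)=\ell\left(f(\zeta),e^{-G(\rho\zeta)/2}\right)+\log\rho^{2N}.
$$
By Lemma \ref{lm:radius}(1), the pull-back of $\Theta_0$ under $\zeta\mapsto\rho\zeta$ converges locally uniformly on $\C^n$, as $\rho\to0$, to
$$
\Theta_\infty=\left(dd^c\ell(f,1)\right)^p .
$$
Fix $\zeta_0\in Z\backslash\{0\}$. Near $\zeta_0$ we have $\Theta_\infty=(dd^c|f|^2)^p$, and $df(\zeta_0)$ has rank $p$. For each subset $I\subset\{1,\dots,n\}$ with $p$ elements, choose $A_I\in GL_n(\C)$ such that $df(\zeta_0)A_Iz=(z_j)_{j\in I}$. Put
$$
T_I(z)=\rho\zeta_0+RA_Iz,
$$
where $R\ge1$ is fixed so large that $T_I^{-1}(\ov{\D}^n)\subset\B_{1/2}$ for all $I$ and all $\rho<1$.

The pull-back of $\sum_IT_I^*\Theta_0$ under $\xi\mapsto\rho\xi$ converges locally uniformly to the sum of the pull-backs of $\Theta_\infty$ under $\xi\mapsto\zeta_0+RA_I\xi$. At $\xi=0$ this limit equals $R^{2p}\beta^p$. Since $\beta^p$ is interior to the strongly positive cone, there is $0<\eta<1/2$, independent of $\rho$, such that for all small $\rho$
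$$
\sum_IT_I^*\Theta_0\ge\frac12\rho^{-2p}\beta^p\ \ \ \ {\rm on}\ \B_{\eta\rho}.
$$
Fix an integer $M\ge2\eta^{-2p}$ and set
$$
r=\eta\rho,\ \ \ \ \Theta=M\sum_IT_I^*\Theta_0,\ \ \ \ \Gamma=\bigcup_IT_I^{-1}(\Gamma_0).
$$
Then $\Theta\ge\theta$ on $\B_r$.

By Lemma \ref{lm:error}, each set $T_I^{-1}(W_k)$ is covered by $C2^k\e_k^{2-2q}$ balls of radius $C\e_k$ centered in it. List all these balls, for all $I$ and $k$, as $B(x_i,r_i)$. There are finitely many for each $k$. On $W_k$ both $t$ and $|f|$ tend uniformly to zero as $k\to\infty$, so the centers accumulate only on $\Gamma$. Put $s_i=r_i/r$, so that
$$
(S_i)_*\theta=r_i^{-2p}\,{\bf 1}_{B(x_i,r_i)}\,\beta^p .
$$
The form $MT_I^*\Theta_0$ is $\ge-Ca_k\beta^p$ on $T_I^{-1}(W_k)$, and is $\ge0$ outside the union of these sets. For a ball belonging to the index $k$, let $b_i$ be the least positive integer with $b_ir_i^{-2p}\ge Ca_k$. Then $\Theta+\sum_ib_i(S_i)_*\theta\ge0$ on $\C^n\backslash\Gamma$. Together with $\Theta\ge\theta$ on $\B_r$, this proves (\ref{eq:key}).

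Recalling that $m=2q-1\le2n-3$ and $\e_k=\rho^{2n}4^{-k}$, we obtain
$$
\sum_is_i^m\le C\rho^{-m}\sum_k2^k\e_k^{2-2q}\e_k^{2q-1}\le C\rho^{2n-m}\le C\rho^3 .
$$
If $p=1$, then $b_i\le C4^k$, whence
$$
\sum_ib_is_i^{2n-2}\le C\rho^{2-2n}\sum_k8^k\e_k^2\le C\rho^{2n+2}.
$$
Thus (1) and (3) hold once $\rho$ is fixed small enough.

For (4), take $v=M\sum_Iv_0\circ T_I$ and $D=\bigcup_IT_I^{-1}(D_0)$, with $v_0$ as in (\ref{eq:v0}). By (\ref{eq:ell}) we have $0\le v_0\le C-\log|f|^2$ on $\D^n$, so $v_0\in L^1(\C^n)$. Also $v_0$ vanishes near every point of $\partial\D^n\backslash\Gamma_0$. The required properties follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bump}]
For a finite word $\alpha=(i_1,\dots,i_k)$ of length $|\alpha|=k\ge0$, put
$$
S_\alpha=S_{i_1}\circ\cdots\circ S_{i_k},\ \ \ s_\alpha=s_{i_1}\cdots s_{i_k},\ \ \ b_\alpha=b_{i_1}\cdots b_{i_k}.
$$
Let $Q=\ov{\B}$. The balls $S_i(Q)$ lie in $\ov{\B}_{3/4}$ and accumulate only on $\Gamma$. Therefore
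$$
F_0=Q,\ \ \ \ F_{k+1}=\Gamma\cup\bigcup_iS_i(F_k)
$$
defines a decreasing sequence of compact sets. Explicitly,
$$
F_k=\bigcup_{|\alpha|<k}S_\alpha(\Gamma)\cup\bigcup_{|\alpha|=k}S_\alpha(Q).
$$
Their intersection is the compact set
$$
F=J\cup\bigcup_\alpha S_\alpha(\Gamma),\ \ \ {\rm where}\ \ J=\bigcap_k\bigcup_{|\alpha|=k}S_\alpha(Q).
$$
Since $\sum_{|\alpha|=k}s_\alpha^m\le2^{-k}$, we have $\Hs^m(J)=0$ and $\Hs^m(F)\le2\Hs^m(\Gamma)<\infty$.

We claim that the family of all balls $S_\alpha(Q)$ is locally finite in $\C^n\backslash F$. For words of a fixed length this follows by induction on the length, because the balls $S_\alpha S_i(Q)$ lie in $S_\alpha(Q)$ and accumulate only on $S_\alpha(\Gamma)\subset F$. On the other hand, a point outside $F$ has a neighborhood disjoint from some $F_k$, and hence from all $S_\alpha(Q)$ with $|\alpha|\ge k$. This proves the claim.

Consequently
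$$
\omega=\sum_\alpha b_\alpha\,(S_\alpha)_*\Theta
$$
is a locally finite sum on $\C^n\backslash F$. It is smooth and closed there, and vanishes outside $\ov{\B}_{3/4}$. Put $\theta_k=\sum_{|\alpha|=k}b_\alpha(S_\alpha)_*\theta$. By (\ref{eq:key}),
$$
\sum_{|\alpha|=k}b_\alpha\,(S_\alpha)_*\Theta\ge\theta_k-\theta_{k+1}\ \ \ \ {\rm on}\ \C^n\backslash F.
$$
At each point outside $F$ we have $\theta_k=0$ for large $k$. Summing over $k$ gives $\omega\ge\theta$, which proves the first part of the theorem.

Now let $p=1$. Define $E$ in the same way as $F$, with $D$ in place of $\Gamma$. Then $E=J\cup\bigcup_\alpha S_\alpha(D)$ is compact, contains $F$, and satisfies $\Hs^{2n-2}(E)\le2\Hs^{2n-2}(D)$. Put
$$
u=\sum_\alpha b_\alpha\,v\circ S_\alpha^{-1}.
$$
This sum is also locally finite on $\C^n\backslash F$. Hence $u\ge0$ has logarithmic poles there, is smooth outside $E$ with $dd^cu=\omega$, and vanishes outside $\ov{\B}_{3/4}$. Finally, $\sum_\alpha b_\alpha s_\alpha^{2n-2}\le2$, so that
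\begin{eqnarray*}
\|\omega\|_{L^1} & \le & \sum_\alpha b_\alpha s_\alpha^{2n-2}\|\Theta\|_{L^1}<\infty,\\
\|u\|_{L^1} & \le & \sum_\alpha b_\alpha s_\alpha^{2n}\|v\|_{L^1}<\infty .
\end{eqnarray*}
\end{proof}

\section{Proofs of Theorems \ref{th:psh} and \ref{th:kahler}}

Theorem \ref{th:bump} can be transplanted to any manifold.

\begin{lemma}\label{lm:transplant}
Let $(X,\gamma)$ be a Hermitian manifold of dimension $n=p+q$, where $p,q\ge1$. Let $K\subset X$ be compact and $U$ a neighborhood of $K$. There are a compact set $F_K\subset U$ with $\Hs^{2q-1}(F_K)<\infty$ and a smooth closed $(p,p)$-form $\omega_K\ge0$ on $X\backslash F_K$, vanishing outside $U$, such that $\omega_K\ge\gamma^p$ on $V\backslash F_K$ for some neighborhood $V$ of $K$.

If $p=1$, then $\omega_K$ has integrable coefficients and equals $dd^cu_K$ outside a compact set $E_K\subset U$ with $\Hs^{2n-2}(E_K)<\infty$. The function $u_K\in L^1(X)\cap C^\infty(X\backslash E_K)$ vanishes outside $U$ and has logarithmic poles on $X\backslash F_K$.
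\end{lemma}

\begin{proof}
Choose finitely many coordinate balls in $U$, each identified with $\B$, such that the corresponding balls $\B_r$ cover $K$. In each of them take the objects of Theorem \ref{th:bump} and extend the forms and functions by zero. Add these up and multiply by a large positive integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:psh}]
Take open sets $K\subset U_1\subset\subset U_2\subset\subset U$. Since $\varphi$ is locally bounded, there is $\psi\in C^\infty(X)$ with $\psi>\varphi$ near $\partial U_1$ and $\psi<\varphi$ near $\partial U_2$. Let $\tilde\varphi$ be equal to $\psi$ on $U_1$, to $\max\{\varphi,\psi\}$ on $U_2\backslash U_1$, and to $\varphi$ on $X\backslash U_2$. If $\varphi$ is smooth, take instead $\tilde\varphi=(1-\chi)\varphi$, where $\chi\in C_0^\infty(U_2)$ equals $1$ on $U_1$.

In both cases $\tilde\varphi$ is locally the sum of a psh function and a smooth function, and it is psh outside $K'=\ov U_2$. So $dd^c\tilde\varphi\ge-A\gamma$ near $K'$ for some constant $A>0$, where $\gamma$ is a fixed Hermitian form. By Lemma \ref{lm:transplant}, $E=E_{K'}$ and $u=\tilde\varphi+(A+1)u_{K'}$ have the required properties.
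\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kahler}]
Assertion (3) is Lemma \ref{lm:transplant} with $K=X$. For the rest of the proof let $p=1$.

Cover $X\backslash F_X$ by open sets on which $u_X=\psi_j-\log|h_j|^2$. On the overlaps $|h_j/h_k|^2=e^{\psi_j-\psi_k}$, so the quotients $h_j/h_k$ are holomorphic and nowhere zero. They are the transition functions of a line bundle, on which the functions $e^{-\psi_j}$ define a smooth metric. Its Chern form $dd^c\psi_j$ agrees with $\omega_X$ on a dense set, hence everywhere. Since $\omega_X\ge\gamma$, this proves (1).

For (2), it is enough to approximate $\gamma$ by closed \emph{semipositive} forms of the stated kind, since we may add small multiples of $\omega_X$. By a partition of unity, we only need to approximate $\chi\gamma$, where $\chi\ge0$ is smooth with compact support in a coordinate chart.

Let $\omega$ be as in Theorem \ref{th:bump}. Integrating its coefficients over $\C^n$, we get a positive definite constant form $H=\int\omega$. For $y\in{\rm supp\,}\chi$, choose $A_y\in GL_n(\C)$ with $A_y^*H=\gamma(y)$. The matrices $A_y$ and their inverses are uniformly bounded. Hence the forms $\omega_y=|\det A_y|^2A_y^*\omega$ have uniformly bounded supports and $L^1$ norms, and $\int\omega_y=\gamma(y)$. Put
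$$
\omega^{(\e)}=\e^2\sum_{y\in\e{\mathbb Z}^{2n}}\chi(y)\,(S_{y,\e})_*\omega_y,\ \ \ \ S_{y,\e}(z)=y+\e z .
$$
This finite sum is smooth, closed and semipositive outside a compact set of finite $\Hs^{2n-3}$ measure. The term indexed by $y$ is supported within distance $O(\e)$ of $y$, has $L^1$ norm $O(\e^{2n})$, and has integral $\e^{2n}\chi(y)\gamma(y)$. Pairing $\omega^{(\e)}$ with a test form therefore gives a Riemann sum for $\chi\gamma$, up to an error $O(\e)$. Thus $\omega^{(\e)}\to\chi\gamma$ weakly.
\end{proof}

\begin{remark}
Theorem \ref{th:kahler} is optimal for all $n$ and $q$. Let $X=(\C^n\backslash\{0\})/(z\sim2z)$ and let $\tau$ be the pull-back of the Fubini-Study form under $X\to{\mathbb P}^{n-1}$. Since $H^2(X,\R)=0$, $\tau$ is exact. Suppose that $\omega>0$ is a smooth closed $(n-q,n-q)$-form outside a closed set $F$ with $\Hs^{2q-1}(F)=0$. By Theorem \ref{th:classical}, it extends to a closed positive current $T$. This is impossible, since
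$$
0=\langle T,\tau^q\rangle\ge\int_{X\backslash F}\omega\wedge\tau^q>0 .
$$
\end{remark}

\section{Proof of Theorem \ref{th:removable}}

We shall use the following facts about a Borel set $E\subset\C^n$ with $\Hs^{2n-2}(E)<\infty$.
\begin{enumerate}
\item[(a)] $E$ is the union of a purely unrectifiable Borel set and of subsets of countably many $C^1$ submanifolds of dimension $2n-2$ (\cite{Mattila}, Chapter 15).
\item[(b)] If $\pi$ is a Lipschitz map into $\R^k$, $k\le2n-2$, then $\Hs^{2n-2-k}(E\cap\pi^{-1}(y))<\infty$ for almost all $y$ (\cite{Mattila}, Theorem 7.7).
\item[(c)] If $E$ is purely unrectifiable, then its projection to $\C^{n-1}$ along almost every complex direction has Lebesgue measure zero.
\item[(d)] If $E$ is closed in a domain, then it is polar (\cite{Mattila}, Theorem 8.7). Hence a psh function on its complement which is locally bounded above near $E$ has a psh extension (Lelong \cite{Lelong}).
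\end{enumerate}
Statement (c) is the Besicovitch-Federer theorem for transversal families of maps (\cite{HJJL}, Theorem 1.2), applied to $\pi_a(z',z_n)=z'-z_na$ with $a$ in a bounded open subset of $\C^{n-1}$. This family is affine in $a$, and it is transversal: if $|z|=1$ and $|\pi_a(z)|$ is small, then the Jacobian $|z_n|^{2n-2}$ of $a\mapsto\pi_a(z)$ is bounded away from zero.

The main step takes place in dimension two. A complex line meeting a totally real surface transversally cannot be pushed off it. But the union of two lines meeting it with opposite signs can be smoothed to a hyperbola which misses it.

\begin{lemma}\label{lm:hyperbola}
Let $E$ be a closed subset of an open set $W\subset\C^2$ with $\Hs^2(E)<\infty$, and let $u\ge0$ be psh on $W\backslash E$. Let $g$ be a $C^1$ function on an open set $V\subset\C$, with graph in $W$ and $\partial g/\partial\bar z$ nowhere zero. Then for almost every $a\in V$, the function $u(a,\cdot)$ is defined and bounded in a punctured neighborhood of $g(a)$.
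\end{lemma}

\begin{proof}
The assertion is local in $a$ and invariant under the substitutions $w\mapsto c_1w+c_2z$, $c_1\neq0$. So we may assume that $V$ is a disc, $W\subset V\times\C$, and
\begin{equation}\label{eq:graph}
|g(z)-g(a)-(\bar z-\bar a)|\le|z-a|/10,\ \ \ \ z,a\in V .
\end{equation}
In particular, $g$ is bi-Lipschitz. For $x=(z,w)\in W$, $a\in V$ and $s>0$, put
$$
h(x)=|w-g(z)|,\ \ \ \ x_a=(a,g(a)),
$$
$$
\Phi_a(x)=(z-a)(w-g(a)),\ \ \ \ \Delta_s=\{\tau\in\C:|\tau+s|<s/2\}.
$$
Suppose $\Phi_a(x)\in\Delta_s$, and write $x-x_a=(\xi,\eta)$. Since ${\rm Re\,}\xi\eta<0$, we have $|\eta-\bar\xi|^2\ge|\xi|^2+|\eta|^2>0$. By (\ref{eq:graph}), it follows that
\begin{equation}\label{eq:cone}
0<|x-x_a|/2\le h(x)\le2|x-x_a| .
\end{equation}
Since also $|\xi\eta|\le2s$, one of $|z-a|$, $|w-g(a)|$ is at most $Cs/h(x)$, with an absolute constant $C$. Thus for fixed $x$ with $h(x)>0$,
\begin{equation}\label{eq:area}
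{\rm area\,}\{a\in V:\Phi_a(x)\in\Delta_s\}\le Cs^2/h(x)^2 .
\end{equation}

Set $E_\e=E\cap\{0<h\le2\e\}$ and
$$
I(a,s,\e)=s^{-2}\int_{E_\e\cap\Phi_a^{-1}(\Delta_s)}|x-x_a|^2\,d\Hs^2(x).
$$
The differential of $\Phi_a$ at $x$ has norm $|x-x_a|$. In view of (\ref{eq:cone}), this gives
\begin{equation}\label{eq:image}
{\rm area}\left(\Delta_s\cap\Phi_a(E\cap B(x_a,\e))\right)\le s^2I(a,s,\e).
\end{equation}
By (\ref{eq:cone}), (\ref{eq:area}) and Fubini's theorem, $\int_VI(\cdot,s,\e)\le C\Hs^2(E_\e)$. By Fatou's lemma the same bound holds for
$$
I(a,\e):=\liminf_{k\to\infty}I(a,2^{-k},\e).
$$
Now $\Hs^2(E_\e)\to0$ as $\e\to0$, and $I(a,\e)$ is monotone in $\e$. Hence $I(a,\e)\to0$ for almost every $a$. By (b) and the bi-Lipschitz property of $g$, for almost every $a$ the two lines $\{z=a\}$ and $\{w=g(a)\}$ also meet $E$ in finite sets.

Fix $a$ with both properties and translate $x_a$ to the origin. Choose $\e$ so small that $I(a,\e)<\pi/8$, the bidisc $P=\{|z|,|w|\le\e/2\}$ lies in $W$, and the coordinate axes meet $E\cap P$ at most in $0$. The disc $\Delta_s$ has area $\pi s^2/4$. So by (\ref{eq:image}) there are arbitrarily small $s$, and sets $A_s\subset\Delta_s$ of area $\pi s^2/8$, such that the annulus
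$$
\Sigma_\tau=\{zw=\tau\}\cap P
$$
misses $E$ for every $\tau\in A_s$. As $\tau\to0$, the boundary of $\Sigma_\tau$ tends to two circles in the axes, which miss $E$. By the maximum principle, $u\le M$ on $\Sigma_\tau$ for $\tau\in A_s$ and $s$ small, with $M$ independent of $\tau$ and $s$.

Let $0<|w|<\e/2$. The function $\phi(\tau)=u(\tau/w,w)$ is subharmonic near $0$, and $\phi\le M$ on $A_s$ for small $s$. The sub-mean value inequality on the disc $|\tau|<2s$ gives
$$
\phi(0)\le\frac M{32}+\frac{31}{32}\sup_{|\tau|<2s}\phi .
$$
Letting $s\to0$ and using upper semicontinuity, we get $u(0,w)=\phi(0)\le M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:removable}]
Let $u\in PSH(\Omega\backslash E)$. By (d), we have to bound $u$ from above near a given point of $E$, say the origin. We may assume that $u\ge0$ and $\Hs^{2n-2}(E)<\infty$. By (a) and the hypothesis,
$$
E\subset E_0\cup\bigcup_kM_k,
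$$
where $E_0\subset E$ is a purely unrectifiable Borel set and the $M_k\subset\Omega$ are $C^1$ submanifolds of codimension two, none of whose tangent spaces is complex.

Consider linear coordinates $(z,w,\zeta)\in\C\times\C\times\C^{n-2}$ and the projection $\pi(z,w,\zeta)=(z,\zeta)$. We claim that for almost every choice of coordinates,
\begin{enumerate}
\item[(i)] $\pi(E_0)$ has measure zero;
\item[(ii)] the $w$-axis meets $E$ in an at most countable set;
\item[(iii)] at almost every point of each $M_k$, $\pi$ is injective on the tangent space $T$, and $T\cap\{\zeta=0\}$ is totally real.
\end{enumerate}
Indeed, (i) is (c), and (ii) follows from (b) for the locally Lipschitz map $\C^n\backslash\{0\}\to{\mathbb P}^{n-1}$. For (iii), write a given non-complex $T$ as $\{{\rm Re\,}l_1={\rm Re\,}l_2=0\}$, with complex linear forms $l_1,l_2$ which are independent over $\C$. The conditions are that ${\rm Im\,}(l_1\bar l_2)$ does not vanish identically on the $w$-axis, and that $l_1,l_2$ remain independent on $\{\zeta=0\}$. Each of them fails only on a proper real algebraic subset of $GL_n(\C)$. So (iii) follows from Fubini's theorem.

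Fix such coordinates. After moving a null set into $E_0$ and subdividing the $M_k$, we may assume that each $M_k$ is a $C^1$ graph $w=g_k(z,\zeta)$ over an open set, with $\partial g_k/\partial\bar z\neq0$. By (ii), there are $R>0$ and a ball $V$ about $0\in\C^{n-1}$ such that
$$
P=\{(z,\zeta)\in\ov V,\ |w|\le R\}\subset\Omega
$$
and $P\cap\{|w|=R\}$ misses $E$. Let $M$ be the maximum of $u$ on $P\cap\{|w|=R\}$.

By (b), for almost every $\zeta$ the corresponding slice of $E$ has finite $\Hs^2$ measure, so Lemma \ref{lm:hyperbola} applies to every $g_k(\cdot,\zeta)$. Hence for almost every $\zeta$, and then almost every $z$, the line $\pi^{-1}(z,\zeta)$ misses $E_0$ and meets $E$ in finitely many points, near each of which $u(z,\cdot,\zeta)$ is bounded. These points are removable for this subharmonic function. If $(z,\zeta)\in V$, the maximum principle gives $u(z,\cdot,\zeta)\le M$ for $|w|\le R$. Thus $u\le M$ almost everywhere in a neighborhood of the origin. By the sub-mean value inequality, this holds at every point of that neighborhood outside $E$.
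\end{proof}

\section{Polar sets for which the extension theorems fail}

We recall two results of \cite{CWW}. The first concerns a closed complete pluripolar set $E\subset\D^{n-1}\times\D_s$, $s<1$. A psh function on $\D^n\backslash E$ extends to $\D^n$ if its restriction to $\{z'\}\times\D$ is locally bounded above near $E$ for all $z'$ in a set of positive measure.

The second says that a bounded complete K\"ahler domain $\Omega$ has the following property. There is a constant $C_\Omega$ such that for every $\varphi\in PSH(\Omega)$ and $a\in\Omega$, some $h\in{\mathcal O}(\Omega)$ satisfies
\begin{equation}\label{eq:OT}
|h(a)|^2=e^{\varphi(a)},\ \ \ \ \int_\Omega|h|^2e^{-\varphi}\le C_\Omega .
\end{equation}
It is shown in \cite{CWW} that this property fails for domains with a smoothly bounded hole. Already a compact polar hole can destroy it, although such a hole is removable for holomorphic functions and for $L^2$ solutions of the $\bar\partial$-equation.

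\begin{proposition}\label{prop:fail}
For each $n\ge2$ there is a compact set $E\subset\ov{\B}_{3/4}$ with $\Hs^{2n-2}(E)<\infty$, in particular a polar set, such that
\begin{enumerate}
\item some smooth integrable psh function on $\D^n\backslash E$ vanishes on $\{z'\}\times\D$ whenever $|z'|>3/4$, but has no psh extension to $\D^n$;
\item property $(\ref{eq:OT})$ fails for the domain $\Omega=\B\backslash E$, whatever the constant.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $E$ and $u$ from Theorem \ref{th:bump}. Since $u\ge0$ and $dd^cu\not\equiv0$ outside $E$, there is $a\in\ov{\B}_{3/4}\backslash E$ with $u(a)>0$. As $u$ vanishes outside $\ov{\B}_{3/4}$, a psh extension would violate the maximum principle. This proves (1).

The open set $\Omega$ is connected, because $\Hs^{2n-1}(E)=0$. Suppose that (\ref{eq:OT}) holds, and let $h_k$ correspond to $\varphi=ku$ and the point $a$. By Hartogs' theorem, $h_k$ extends holomorphically to $\B$. The maximum principle and the sub-mean value inequality give
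$$
e^{ku(a)}\le\max_{|z|=7/8}|h_k|^2\le C\int_{\B\backslash\ov{\B}_{3/4}}|h_k|^2\le C\int_\Omega|h_k|^2e^{-ku}\le C\,C_\Omega,
$$
which is false for large $k$.
\end{proof}

\end{document}
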